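# Minimal real-analytic diffeomorphisms of the 2-torus that are strongly spreading and have countable Lebesgue spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kocsard and Koropecki proved that weak spreading is generic in the $C^\infty$-closure of the conjugates of translations of $\mathbb T^2$. We show that this closure contains a dense set of real-analytic diffeomorphisms that are strongly spreading, minimal and uniquely ergodic, and have countable Lebesgue spectrum. In particular, they are mixing. Area-preserving examples exist arbitrarily close to any translation on any prescribed complex strip.

## 1. Introduction

Let $R_\alpha$ denote translation by $\alpha$, let $\mu$ be Lebesgue measure on $\mathbb T^2$, and put $e(s)=e^{2\pi i s}$. We use the same letter for a torus map and a chosen lift to $\mathbb R^2$.

Let $\overline{\mathcal O}$ be the $C^\infty$-closure of the set of maps $HR_\alpha H^{-1}$ with $H\in\mathrm{Diff}^\infty(\mathbb T^2)$. Let $\overline{\mathcal O}_\mu$ be the closure of the set of those with $H$ preserving $\mu$. The latter is the area-preserving class used in [E] and in the proofs of [KK].

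Following [KK], a homeomorphism $f$ homotopic to the identity is *weakly spreading* if, for every nonempty open $U\subset\mathbb R^2$ and all $\varepsilon,\rho>0$, there is $k>0$ such that $f^k(U)$ is $\varepsilon$-dense in some ball of radius $\rho$. It is *strongly spreading* if this holds for all sufficiently large $k$. Strong spreading implies topological mixing.

### Previous results

* A generic element of $\overline{\mathcal O}$ is minimal and uniquely ergodic, by Fathi and Herman [FH].
* Kocsard and Koropecki [KK] proved that weak spreading is generic in $\overline{\mathcal O}$ and $\overline{\mathcal O}_\mu$, and gave analytic examples. They noted that no topologically mixing element of $\overline{\mathcal O}$ was known. The strongly spreading example they mention, suggested by Boyland, uses Markov partitions.
* Einabadi [E] proved that generic elements also have generalized rotation sets of every centrally symmetric compact convex shape. Like weak spreading, this concerns subsequences of iterates.
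* Avila announced a minimal smooth diffeomorphism whose rotation set is a nondegenerate segment (see [Ko]). Kocsard [Ko] proved that such a map is topologically mixing and has bounded deviations in one direction. It is therefore not even weakly spreading, and its rotation set rules out unique ergodicity.
* Fayad, Forni and Kanigowski [FFK] obtained countable Lebesgue spectrum for area-preserving flows on $\mathbb T^2$ with a fixed point.
* In higher dimensions there are minimal analytic flows that are mixing (Fayad [F]) or have countable Lebesgue spectrum (Abdedou, Fayad and Kessi [AFK]). The recent preprint [O] constructs a smooth diffeomorphism of $\mathbb T^3$ with simple Lebesgue spectrum.

### New results

We prove a measure-theoretic strengthening of strong spreading. All $C^j$-norms below are uniform norms on $\mathbb R^2$. For $v\in L^1(\mathbb R^2)$ put
$$[v]=\sup\Big\{\Big|\int v\,\operatorname{div}w\Big| \;:\; w:\mathbb R^2\to\mathbb R^2,\ \|w\|_{C^3}\le1\Big\}\le 2\|v\|_1 .$$
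This seminorm measures how far $v$ is from being translation invariant. Call an area-preserving $f$ *flattening* if $[v\circ f^{-k}]\to0$ as $|k|\to\infty$, for every $v\in L^1(\mathbb R^2)$. Write
$$\Omega_\Delta=\{z\in\mathbb C^2:|\operatorname{Im}z_1|,|\operatorname{Im}z_2|<\Delta\}.$$

**Theorem 1.** *Let $\alpha_*\in\mathbb R^2$ and $\Delta,\varepsilon>0$. There is a real-analytic area-preserving diffeomorphism $f\in\overline{\mathcal O}_\mu$ whose lift extends holomorphically to $\Omega_\Delta$, satisfies $|f-R_{\alpha_*}|<\varepsilon$ there, and has the following properties.*

1. *It is flattening and strongly spreading.*
2. *It is minimal and uniquely ergodic.*
3. *On the space $L^2_0(\mu)$ of mean-zero functions it has Lebesgue spectrum of infinite multiplicity. In particular, it is mixing.*

**Corollary 2.** *The real-analytic, minimal, uniquely ergodic, strongly spreading diffeomorphisms with countable Lebesgue spectrum form a dense subset of $\overline{\mathcal O}$ and of $\overline{\mathcal O}_\mu$. The strongly spreading elements are meagre in both spaces, so "dense" cannot be improved to "generic".*

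Weak spreading is a $G_\delta$ condition, so Corollary 2 contains the main theorem of [KK]. To my knowledge, the existence of a diffeomorphism of $\mathbb T^2$ satisfying (2) together with either strong spreading or measure-theoretic mixing is new even in class $C^\infty$. Our conjugacies are not entire, and we do not claim that the examples lie in the space $\overline{\mathcal O}{}^\omega_\rho$ of [KK].

### Method

We use approximation by conjugation [AK], but the approximants are conjugate to nonlinear shears instead of periodic maps. A shear stretches at all large times. The difficulty is to replace it by a shear along a new foliation without losing the stretching at intermediate times.

We add a transverse drift of size $1/\lambda$. On its own, this drift would undo the stretching after a time of order $\lambda$. We therefore also change time slightly. Whenever an orbit drifts across certain resonant circles, it acquires a displacement of size $\lambda^{-3/4}$ that depends on the orbit. The old shear amplifies this displacement by a factor $\lambda$, so new stretching appears before the old stretching disappears.

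Stretching alternately in two directions, on overlapping time intervals, is an idea of Fayad [F]. As I understand it, non-periodic approximants also underlie Avila's example. Our final multiplicity argument is in the spirit of [FFK]. The proofs use only standard tools, chiefly one-dimensional stationary phase and the spectral theorem.

## 2. Two reductions

**Lemma 3.** *A flattening map is strongly spreading. More precisely, let $U$ be nonempty, bounded and open, and let $\varepsilon,\rho>0$. The proportion of $z\in U$ for which $f^k(U)$ is $\varepsilon$-dense in the ball of radius $\rho$ about $f^k(z)$ tends to $1$ as $|k|\to\infty$.*

*Proof.* Let $v_k$ be the normalized indicator of $f^k(U)$, so that $[v_k]\to0$. By mollification, choose $0\le\varphi_k\le1$ equal to $1$ on $f^k(U)$, vanishing outside its $\varepsilon/2$-neighbourhood, and bounded in $C^3$ independently of $k$. For $\xi\in\mathbb R^2$,
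$$\varphi_k(z+\xi)-\varphi_k(z)=\operatorname{div}\Big(\xi\int_0^1\varphi_k(z+s\xi)\,ds\Big).$$
Hence $\int\varphi_k(z+\xi)v_k(z)\,dz\to1$. Apply this to every $\xi$ in a finite $\varepsilon/2$-net of the ball of radius $\rho$ about $0$. ∎

*Proof of Corollary 2 from Theorem 1.* Lifts of torus diffeomorphisms are bi-Lipschitz, so all the listed properties are invariant under analytic conjugacy. By Theorem 1, every $HR_\alpha H^{-1}$ with $H$ analytic is a limit of maps with these properties.

Analytic diffeomorphisms are dense among smooth ones, and the same holds in the area-preserving class. Indeed, let $H_1$ be an analytic approximation of an area-preserving $H$. Put $j=|\det DH_1|$ and $\bar j(x)=\int_0^1j(x,s)\,ds$. Then
$$H_2(x,y)=\Big(\int_0^x\bar j,\ \frac1{\bar j(x)}\int_0^yj(x,s)\,ds\Big)$$
is close to the identity and has Jacobian $j$. So $H_1H_2^{-1}$ is an analytic area-preserving approximation of $H$. This proves density.

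For each $n$, the condition "$d_{C^0}(f^k,\mathrm{id})<1/n$ on $\mathbb T^2$ for some $k\ge n$" is open and holds for all conjugates of translations. A map satisfying all these conditions is not topologically mixing. This classical argument gives meagreness. ∎

## 3. Models and the inductive step

A **model** $\mathfrak m$ of width $\Delta$ consists of the following data.

* A vector $\alpha\in\mathbb Q^2$ and an integer $q\ge1$ with $q\alpha_1\in\mathbb Z$.
* Real-analytic $1/q$-periodic functions $\Psi,a:\mathbb R\to\mathbb R$. Modulo $1/q$, the function $\Psi$ has exactly two critical points. Both are nondegenerate, and $a$ vanishes at exactly one of them. Let $\mathcal C\subset\mathbb R$ be the set of critical points at which $a\ne0$. It is a coset of $\frac1q\mathbb Z$.
* An open interval $J\ni0$ on which $\Psi''\neq0$, with $\bar J\cap\mathcal C=\emptyset$. In particular $|J|<1/q$.
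* A real-analytic torus diffeomorphism $\Xi=(\Xi_1,\Xi_2)$ with Jacobian $\pm1$.

We put
$$S(x,y)=(x+\alpha_1,\ y+\alpha_2+\Psi'(x)),\qquad f=\Xi^{-1}S\,\Xi ,$$
and we require that $f$, $\Xi$, $\Psi\circ\Xi_1$ and $a\circ\Xi_1$ extend holomorphically to $\Omega_\Delta$.

The map $f$ lies in $\overline{\mathcal O}_\mu$. Indeed, if
$$\Gamma(x,E)=(x,\ E+\lambda\Psi(x)),$$
then $\Gamma R_{\alpha+(1/\lambda,0)}\Gamma^{-1}\to S$ in $C^\infty$ as $\lambda\to\infty$.

**Two numerical quantities.** For a $C^2$-bounded family $\mathcal F$ of functions on $\mathbb R^2$, put
$$\operatorname{Av}_Lu(x,y)=\frac1L\int_0^Lu(x,y+s)\,ds,\qquad V(\mathcal F)=\limsup_{L\to\infty}\ \sup_{u\in\mathcal F}\|\operatorname{Av}_Lu\|_\infty .$$
We will use the identity
$$u=\operatorname{Av}_Lu+\partial_yw_L,\qquad w_L(x,y)=-\int_0^L(1-s/L)\,u(x,y+s)\,ds. \tag{1}$$
Associate with $\mathfrak m$ the families
$$\mathcal U=\{(\operatorname{div}w)\circ\Xi^{-1}:\|w\|_{C^3}\le1\},$$
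$$\mathcal U^\sharp=\{u(x+s,y)-u(x,y):u\in\mathcal U,\ 0\le s\le1\}.$$
Set $V(\mathfrak m)=V(\mathcal U)$ and $W(\mathfrak m)=V(\mathcal U^\sharp)$. Since $\Xi$ preserves area, the elements of $\mathcal U$ are the divergences of the vector fields $\Xi_*w$, which form a $C^3$-bounded family.

**Spectral notation.** For $u,u'\in L^2(\mu)$, define the complex measure $\sigma_{u,u'}(f)$ on $\mathbb T$ by
$$\int e(k\omega)\,d\sigma_{u,u'}(f)=\int (u\circ f^k)\,\overline{u'}\,d\mu .$$
Its total variation satisfies
$$\|\sigma_{u,u'}(f)\|\le\|u\|_2\|u'\|_2. \tag{2}$$
Let $\mathcal K_S\subset L_0^2(\mu)$ consist of the functions that vanish outside $(J+\frac1q\mathbb Z)\times\mathbb T$ and have zero mean on almost every vertical circle. Put $\mathcal K(\mathfrak m)=\{u\circ\Xi:u\in\mathcal K_S\}$.

**Proposition 4.** *Let $\mathfrak m$ be a model of width $\Delta$, and let $0<\Delta'<\Delta$. For each integer $d\ge1$ and each sufficiently large integer $\lambda$ there is a model $\mathfrak m^+$ of width $\Delta'$, with map $f^+$, such that the following hold for fixed $d$ as $\lambda\to\infty$.*

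**(a)** *$f^+\to f$ uniformly on $\Omega_{\Delta'}$.*

**(b)** *Every choice of $f^+$-invariant probability measures converges weakly to $\mu$.*

**(c)** *For every $v\in L^1(\mathbb R^2)$,*
$$\limsup_{\min(\lambda,|k|)\to\infty}\,[v\circ(f^+)^{-k}]\le V(\mathfrak m)\|v\|_1 .$$

**(d)** *$\limsup V(\mathfrak m^+)\le W(\mathfrak m)$, and $W(\mathfrak m^+)\to0$.*

**(e)** *For $u,u'\in\mathcal K(\mathfrak m)$, $\ \|\sigma_{u,u'}(f^+)-\sigma_{u,u'}(f)\|\to0$.*

*Moreover:*

**(f)** *For every $u\in L^2_0(\mu)$, $\ \lim_{d\to\infty}\limsup_{\lambda\to\infty}\operatorname{dist}(u,\mathcal K(\mathfrak m^+))=0$.*

In (c) no relation between $k$ and $\lambda$ is assumed. This is what controls all intermediate times.

Sections 4–6 prove the proposition. Constants there may depend on $\mathfrak m$ and $d$, but never on $\lambda$ or $k$.

## 4. Construction of the next model

### 4.1. The time change

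Fix an integer $Q\ge1$ with $Q\alpha_2\in\mathbb Z$. Define a trigonometric polynomial of period $1/Q$ by
$$h(E)=\int_0^E\big(1-\gamma\sin^{2d}(\pi Qs)\big)\,ds,\qquad \gamma^{-1}=\int_0^1\sin^{2d}(\pi s)\,ds .$$
There is $\ell\in(0,\frac1{2Q})$ such that $h'>0$ on $(-\ell,\ell)$ and $h'<0$ on $(\ell,\frac1Q-\ell)$. Since $\sin(\pi Q\ell)=\|\sin\pi s\|_{L^{2d}[0,1]}$, we have
$$2Q\ell\to1\quad\text{as }d\to\infty. \tag{3}$$

Put
$$\eta=\lambda^{-3/4},\qquad r(E)=\frac{\exp(\eta h(E))}{\int_0^1\exp(\eta h)}=1+\sum_{j\in Q\mathbb Z\setminus\{0\}}r_j\,e(jE).$$
The function $r$ is entire, has no complex zeros, and satisfies $r'=\eta h'r$. On every fixed strip $r-1=O(\eta)$. Hence $|r_j|\le C_\rho\,\eta\exp(-\rho|j|)$ for every $\rho>0$.

Let $c(\nu)=\int_0^1a(x)e(\nu\Psi(x))\,dx$. In the stationary phase expansion of $c(\nu)$, only the points of $\mathcal C$ contribute at leading order, and their contributions are equal. So $|c(\nu)|\ge c_0|\nu|^{-1/2}$ for some $c_0>0$ and all large $|\nu|$. For large $\lambda$ we can therefore define
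$$b(y)=\sum_{j\in Q\mathbb Z\setminus\{0\}}b_j\,e(jy),\qquad b_j=\frac{r_j}{c(j\lambda)} .$$
For every $\rho>0$,
$$|b_j|\le C'_\rho\,\lambda^{-1/4}\exp(-\rho|j|). \tag{4}$$
Thus $b$ and its mean-zero primitive $B$ are entire, real on $\mathbb R$, $1/Q$-periodic, and $O(\lambda^{-1/4})$ on every fixed strip.

Define
$$p(x,E)=1+a(x)\,b(E+\lambda\Psi(x)),\qquad \tau(x,E)=\int_0^xp(s,E)\,ds .$$
The choice of $b_j$ gives $\int_0^1p(x,E)\,dx=r(E)$. Since $p$ is $1/q$-periodic in $x$,
$$\tau(x+1/q,E)=\tau(x,E)+r(E)/q. \tag{5}$$

For $x,X\notin\mathcal C$, let $N=N(x,X)$ be the integer for which $x$ and $X-N/q$ lie in the same component of $\mathbb R\setminus\mathcal C$.

**Lemma 5.** *If $x$ and $X$ are at distance at least $\kappa>0$ from $\mathcal C$, then, uniformly in $x,X,E$,*
$$\tau(X,E)-\tau(x,E)=X-x+\frac Nq\,(r(E)-1)+O_\kappa(\lambda^{-5/4}),$$
$$\partial_E\tau(X,E)-\partial_E\tau(x,E)=\frac Nq\,r'(E)+O_\kappa(\lambda^{-5/4}).$$

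*Proof.* By (5) we may assume $N=0$. Then
$$\tau(X,E)-\tau(x,E)-(X-x)=\sum_jb_j\,e(jE)\int_x^Xa(s)\,e(j\lambda\Psi(s))\,ds .$$
The function $a/\Psi'$ extends smoothly to $\mathbb R\setminus\mathcal C$. One integration by parts therefore bounds the last integral by $C_\kappa/(|j|\lambda)$. Now use (4), both for this series and for its $E$-derivative. ∎

### 4.2. The new coordinates

Put
$$M(x,y)=(x,\ y+a(x)B(y)),\qquad Y(E)=\int_0^Er,\qquad \theta(x,E)=\frac{\tau(x,E)}{r(E)},$$
$$A(x,E)=(Y(E),\theta(x,E)),\qquad \Theta=M\,\Gamma A^{-1}.$$
By (5), $\theta-x$ is periodic. Uniformly on $\mathbb R^2$,
$$M-\mathrm{id},\quad p-1,\quad r-1,\quad\theta-x\quad\text{are }O(\lambda^{-1/4}). \tag{6}$$
For large $\lambda$, the maps $M\Gamma$ and $A$ are analytic torus diffeomorphisms with Jacobians $p$ and $-p$. So $\Theta$ has Jacobian $-1$.

The function $r$ has mean $1$ and the same intervals of monotonicity as $h$. Modulo $1/Q$, the equation $r=1$ therefore has exactly two solutions, $E_0\in(-\ell,\ell)$ and $E_1\in(\ell,\frac1Q-\ell)$, and $r'\neq0$ at both. Define $\mathfrak m^+$ by
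$$\alpha^+=(\alpha_2,\ \alpha_1+1/\lambda),\qquad q^+=Q,\qquad J^+=Y((-\ell,\ell)),\qquad\Xi^+=\Theta^{-1}\Xi,$$
$$\Psi^+(Y(E))=\frac{E-Y(E)}\lambda,\qquad a^+(Y(E))=\sin^2\big(\pi Q(E-E_0)\big).$$
At the point $Y(E)$ we have
$$(\Psi^+)'=\frac{1/r-1}{\lambda},\qquad(\Psi^+)''=-\frac{r'}{\lambda r^3}.$$
So all the real conditions on a model hold, with $\mathcal C^+=Y(E_1)+\frac1Q\mathbb Z$. Holomorphic extension is checked in §4.3.

The new shear is
$$S^+(Y(E),\theta)=\Big(Y(E)+\alpha_2,\ \theta+\alpha_1+\frac1{\lambda r(E)}\Big).$$
Put $G=\Theta S^+\Theta^{-1}$, so that $f^+=\Xi^{-1}G\,\Xi$. Define flows $T^s$ and $\Phi^s$ by
$$T^s(x,E)=(X,E)\quad\text{where }\tau(X,E)=\tau(x,E)+s/\lambda,$$
$$\Phi^s=M\Gamma\,T^s(M\Gamma)^{-1}.$$
The maps $M$, $\Gamma$ and $T^s$ commute with translations by $\frac1q\mathbb Z\times\frac1Q\mathbb Z$, and $AR_\alpha=R_{(\alpha_2,\alpha_1)}A$. Consequently
$$G=R_\alpha\Phi^1,\qquad S=R_\alpha\Phi_0^1,\qquad\text{where }\ \Phi_0^s(x,y)=(x,\ y+s\Psi'(x)), \tag{7}$$
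and $R_\alpha$ commutes with both flows.

### 4.3. Holomorphic extension and proof of (a)

Write $M^{-1}(x,y)=(x,K(x,y))$. Fix $\rho>0$. For large $\lambda$, the contraction principle solves the equation $\delta+\mathsf a\,B(\mathsf y+\delta)=0$ by a holomorphic function $\delta(\mathsf a,\mathsf y)$ on $\{|\mathsf a|<\rho,\ |\operatorname{Im}\mathsf y|<\rho\}$, with $|\delta|\le1$. If $\rho>\|a\|_\infty$, then
$$K(x,y)=y+\delta(a(x),y).$$

The generator of $T^s$ is $(\lambda p)^{-1}\partial_x$. Its contraction with $p\,dx\wedge dE=(M\Gamma)^*(dx\wedge dy)$ is $dE/\lambda$. So $\Phi^s$ is the Hamiltonian flow of $E/\lambda=K/\lambda-\Psi$, while $\Phi_0^s$ is that of $-\Psi$. It follows that $P_s=\Xi^{-1}\Phi_0^{-s}\Phi^s\,\Xi$ is generated by the time-dependent Hamiltonian
$$\pm\lambda^{-1}K\circ\Phi^s_0\circ\Xi=\pm\lambda^{-1}\Big(\Xi_2+s\Psi'(\Xi_1)+\delta\big(a(\Xi_1),\ \Xi_2+s\Psi'(\Xi_1)\big)\Big). \tag{8}$$
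By (7), $f^+=f\circ P_1$.

The function $\Psi'(\Xi_1)=\pm\det D(\Psi\circ\Xi_1,\Xi_2)$ extends holomorphically to $\Omega_\Delta$. By periodicity, $a(\Xi_1)$, $\Psi'(\Xi_1)$, $\operatorname{Im}\Xi_2$, $D\Xi$ and $Df$ are bounded on each smaller strip.

Fix $\Delta'<\Delta_1<\Delta_2<\Delta$, and take $\rho$ large. For large $\lambda$ and $0\le s\le1$, the function (8) is holomorphic on $\Omega_{\Delta_2}$. By Cauchy's estimates its gradient is $O(1/\lambda)$ on $\Omega_{\Delta_1}$. Thus $P_1$ extends to $\Omega_{\Delta'}$, where $P_1-\mathrm{id}=O(1/\lambda)$. This gives the extension of $f^+$ and proves (a).

Next, $\widehat E=K\circ\Xi-\lambda\Psi\circ\Xi_1$ extends to $\Omega_{\Delta'}$, and
$$\Xi^+=\big(Y(\widehat E),\ \tau(\Xi_1,\widehat E)/r(\widehat E)\big).$$
The functions $\Xi_1^+$, $\Psi^+\circ\Xi_1^+$, $a^+\circ\Xi_1^+$ and $1/r(\widehat E)$ are entire functions of $\widehat E$, so they extend too. Finally, integrating along the straight segment from $0$ to $z$,
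$$\tau(\Xi_1(z),E)=\tau(\Xi_1(0),E)+\int_{[0,z]}\Big(1+a(\Xi_1)\,b\big(E+\lambda\Psi(\Xi_1)\big)\Big)\,d\Xi_1 .$$
The right side is holomorphic on $\Omega_\Delta\times\mathbb C$, because $\Omega_\Delta$ is convex and $b$ is entire. Hence $\mathfrak m^+$ is a model of width $\Delta'$. ∎

### 4.4. Proof of (b)

Let $\nu$ be a weak limit of $G$-invariant probability measures along a sequence $\lambda\to\infty$. It suffices to show $\nu=\mu$. By (a), $\nu$ is $S$-invariant.

View $r(E)$ and $\theta$ as functions of $(x,y)$ through $(M\Gamma)^{-1}$. Then $r\circ G=r$ and $\theta\circ G=\theta+\alpha_1+1/(\lambda r)$. Fix an integer $m\ne0$. For large $\lambda$, the function
$$\varphi=\frac{e(m\theta)}{e(m\alpha_1+m/(\lambda r))-1}$$
is continuous on $\mathbb T^2$, and $e(m\theta)=\varphi\circ G-\varphi$. By (6), it follows that $\int e(mx)\,d\nu=0$. So the $x$-marginal of $\nu$ is Lebesgue measure.

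The map $S^{qQ}$ rotates the vertical circle over $x$ by $qQ\Psi'(x)$, which is irrational for almost every $x$. The conditional measures of $\nu$ on these circles are therefore Lebesgue, and $\nu=\mu$. ∎

## 5. Stretching at all times

**Lemma 6.** *Suppose that $g_i\to g$ in $C^2_{\rm loc}(\mathbb R)$, that $g$ is real-analytic and nonconstant, and that $|k_i|\to\infty$. Then for every $\varphi\in L^1(\mathbb R)$,*
$$\sup_{\|w\|_{C^1}\le1}\Big|\int(\partial_yw)(x,k_ig_i(x))\,\varphi(x)\,dx\Big|\to0,$$
*where $w$ ranges over scalar functions on $\mathbb R^2$.*

*Proof.* By density, assume that $\varphi$ is smooth with compact support in $\{g'\ne0\}$. On that support,
$$(\partial_yw)(x,k_ig_i)=\frac1{k_ig_i'}\Big(\frac d{dx}\,w(x,k_ig_i)-(\partial_xw)(x,k_ig_i)\Big).$$
An integration by parts gives the bound $O(1/|k_i|)$. ∎

The next lemma is the main estimate.

**Lemma 7.** *For every $v\in L^1(\mathbb R^2)$,*
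$$\sup_{\|w\|_{C^2}\le1}\Big|\int\big((\partial_yw)\circ G^k\big)\,v\Big|\to0\qquad\text{as }\min(\lambda,|k|)\to\infty .$$

*Proof.* We may assume $v\in C_c^\infty$. Consider any sequence of triples $(\lambda,k,w)$ with $\lambda,|k|\to\infty$. After passing to a subsequence, $t=k/\lambda$ converges to some $t_*\in[-\infty,\infty]$.

Define $X=X(x,E)$ by $\tau(X,E)-\tau(x,E)=t$. Then
$$G^kM\Gamma(x,E)=M\Gamma(X,E)+k\alpha .$$
We absorb the translation $k\alpha$ into $w$ and change variables by $M\Gamma$. By (6), and because $\Gamma$ preserves area, the integral equals $I+o(1)$, where
$$I=\iint(\partial_yw)(\Gamma(X,E))\ v(\Gamma(x,E))\,dx\,dE .$$

*Cutoffs.* Fix $\epsilon>0$. Choose smooth $1$-periodic functions $\zeta,\zeta_1$ with values in $[0,1]$ and mean greater than $1-\epsilon$. We take $\zeta$ to vanish near the zeros of $\Psi'$, and $\zeta_1$ to vanish near the zeros of $h'$. Let $I_0$ and $I_1$ be obtained from $I$ by inserting, respectively, the factors
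$$\beta(x,X):=\zeta(x)\zeta(X)\mathbf 1_{N(x,X)=0}\qquad\text{and}\qquad\zeta(x)\zeta(X)\zeta_1(E)\mathbf 1_{N(x,X)\ne0}.$$
These factors are smooth and $\mathbb Z^2$-periodic in $(x,E)$. The $\mathbb Z^2$-periodization of $|v\circ\Gamma|$ is bounded independently of $\lambda$. Also $\partial_xX=p(x,E)/p(X,E)\ge1/2$. Hence
$$|I-I_0-I_1|\le C_v\,\epsilon .$$
It remains to show that $I_0,I_1\to0$ for fixed cutoffs.

*Orbits that have crossed $\mathcal C$.* On the support of the factor defining $I_1$, we have $|N|\ge1$, and $h'(E)$ and $\Psi'(X)$ are bounded away from zero. Since $\lambda^{-5/4}=o(\eta)$, Lemma 5 gives, uniformly,
$$\partial_EX=-\frac{\partial_E\tau(X,E)-\partial_E\tau(x,E)}{p(X,E)}=-\frac{N\eta\, h'(E)}q\,(1+o(1)).$$
Put $\Lambda=-\lambda\eta N\,\Psi'(X)h'(E)/q$. Its modulus is comparable to $|N|\lambda^{1/4}$. With the derivatives of $w$ evaluated at $\Gamma(X,E)$,
$$\frac d{dE}\,w(\Gamma(X,E))=\partial_xw\cdot\partial_EX+\partial_yw\cdot\big(1+\lambda\Psi'(X)\,\partial_EX\big)=\Lambda\,\big(\partial_yw+o(1)\big).$$
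Therefore
$$I_1=\iint\mathcal A\ \frac d{dE}\,w(\Gamma(X,E))\,dE\,dx+o(1),$$
where
$$\mathcal A=-\frac{q\,\mathbf 1_{N\neq0}}{\lambda\eta N}\ \zeta(x)\,\frac{\zeta(X)}{\Psi'(X)}\,\frac{\zeta_1(E)}{h'(E)}\ v(x,E+\lambda\Psi(x)).$$
The integer $N$ is locally constant on the support of the cutoffs, so $\mathcal A$ is smooth. Its support is compact, with area at most that of $\operatorname{supp}v$. Moreover,
$$|\partial_E\mathcal A|\le C\,\frac{1+|N|\eta}{\lambda\eta|N|}=O(\lambda^{-1/4}).$$
Integration by parts in $E$ gives $I_1\to0$.

*Orbits that have not crossed $\mathcal C$.* Suppose that $\beta(x,X)\neq0$ or $\beta(x,x+t)\ne0$. Then Lemma 5 and $p\ge1/2$ give $X=x+t+O(\lambda^{-5/4})$, and hence
$$\Gamma(X,E)=\Gamma(x+t,E)+O(\lambda^{-1/4}).$$
The functions $\beta$ and $\partial_yw$ are uniformly Lipschitz. Substituting $y=E+\lambda\Psi(x)$, we obtain
$$I_0=\iint\beta(x,x+t)\,(\partial_yw)\big(x+t,\ y+kg_t(x)\big)\,v(x,y)\,dx\,dy+o(1),$$
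where $g_t(x)=\int_0^1\Psi'(x+st)\,ds$.

There is $\kappa>0$ such that $\beta(x,x+t)=0$ whenever $|t|>1/q-\kappa$. So $I_0\to0$ if $|t_*|\ge1/q$.

Suppose that $|t_*|<1/q$. Then the analytic function $g_{t_*}$ is nonconstant. This is clear if $t_*=0$. If $t_*\neq0$ and $g_{t_*}$ were constant, it would vanish, since it has mean zero. Then $\Psi$ would have period $t_*$, which is impossible because it has a unique maximum point modulo $1/q$.

Now replace $\beta(x,x+t)$ by $\beta(x,x+t_*)$, at a cost $o(1)$. Apply Lemma 6 for each fixed $y$, and then dominated convergence in $y$. This gives $I_0\to0$. ∎

*Proof of (c).* We have
$$[v\circ(f^+)^{-k}]=\sup_{u\in\mathcal U}\Big|\int(u\circ G^k)\,(v\circ\Xi^{-1})\Big| .$$
Fix $L$ and use (1). The functions $w_L$ are bounded in $C^2$, so by Lemma 7 the upper limit in (c) is at most $\sup_{\mathcal U}\|\operatorname{Av}_Lu\|_\infty\|v\|_1$. Let $L\to\infty$. ∎

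*Proof of (d).* For a $C^2$-bounded family $\mathcal F$, put
$$\langle u\rangle_{E,x_0,L}=\frac1L\int_{x_0}^{x_0+L}u(x,E+\lambda\Psi(x))\,dx,$$
$$V_\lambda(\mathcal F)=\limsup_{L\to\infty}\ \sup_{u\in\mathcal F,\,E,\,x_0}|\langle u\rangle_{E,x_0,L}|.$$
By Lemma 6, the integrals $\int_j^{j+1}(\partial_yw)(x,E+\lambda\Psi(x))\,dx$ tend to $0$ uniformly in $j\in\mathbb Z$, $E\in\mathbb R$ and $\|w\|_{C^1}\le1$. Together with (1), this gives
$$\limsup_{\lambda\to\infty}V_\lambda(\mathcal F)\le V(\mathcal F). \tag{9}$$

The family associated with $\mathfrak m^+$ is $\{u\circ\Theta:u\in\mathcal U\}$. We have $\Theta(Y(E),\theta(x,E))=M\Gamma(x,E)$ and $\partial_x\theta=p/r$. So (6) gives
$$\operatorname{Av}_L(u\circ\Theta)(Y(E),x_0)=\langle u\rangle_{E,x_0,L}+O(\lambda^{-1/4}\|u\|_{C^1})\qquad(L\ge1). \tag{10}$$

Increasing $Y$ by $s\in[0,1]$ increases $E$ by some $s'\in[0,1]$. Hence $W(\mathfrak m^+)\le V_\lambda(\mathcal F_0)+o(1)$, where
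$$\mathcal F_0=\{u(x,y+s')-u(x,y):u\in\mathcal U,\ 0\le s'\le1\}.$$
Clearly $V(\mathcal F_0)=0$. By (9), $W(\mathfrak m^+)\to0$.

Next write $u\in\mathcal U$ as $\partial_xw_1+\partial_yw_2$, with $w_1,w_2$ uniformly bounded in $C^3$. Then
$$u(x,y)=\big(w_1(x+1,y)-w_1(x,y)\big)+\partial_y\!\int_0^1\!w_2(x+s,y)\,ds-\int_0^1\!\big(u(x+s,y)-u(x,y)\big)\,ds .$$
The first term contributes $O(1/L)$ to $\langle u\rangle_{E,x_0,L}$, because $\Psi$ is $1$-periodic and the integral telescopes. The second terms form a $C^2$-bounded family with $V=0$. The third is an average of elements of $\mathcal U^\sharp$. By (9) and (10),
$$\limsup V(\mathfrak m^+)\le V(\mathcal U^\sharp)=W(\mathfrak m).\qquad∎$$

## 6. Spectral measures

*Proof of (e).* By polarization, it suffices to show that $\|\sigma_{u,u}(G)-\sigma_{u,u}(S)\|\to0$ for $u\in\mathcal K_S$.

*Reduction to flows.* Translations by $\frac1q\mathbb Z\times\frac1Q\mathbb Z$ form a finite group of torus maps. This group preserves $\mathcal K_S$ and commutes with $S$ and $G$. Its joint eigenspaces are orthogonal and invariant under $S$ and $G$. So we may assume that $u$ is a joint eigenfunction, with
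$$u(x+1/q,y)=e(l/q)\,u(x,y),\qquad u\circ R_\alpha=e(\omega_0)\,u .$$
By (2) and density, we may also assume that on $J\times\mathbb T$ it is a finite sum
$$u(x,y)=\sum_{m\neq0}U_m(x)\,e(my),\qquad U_m\in C_c^\infty(J).$$
By (7), $\sigma_{u,u}(S)$ and $\sigma_{u,u}(G)$ are the images under $\omega\mapsto\omega+\omega_0\bmod1$ of the spectral measures of $u$ for the flows $\Phi_0^s$ and $\Phi^s$. It suffices to compare these two measures on $\mathbb R$.

*The flow $\Phi_0^s$.* Its correlation function is $q\sum_m\int_J|U_m|^2e(sm\Psi')\,dx$. Since $\Psi'$ is strictly monotone on $J$, the spectral measure has density $D=q\sum_mD_m$, where
$$D_m(\omega)=\frac{|U_m(x)|^2}{|m\Psi''(x)|}\quad\text{if }\omega=m\Psi'(x)\text{ with }x\in J,$$
and $D_m(\omega)=0$ otherwise.

*The flow $\Phi^s$.* In the coordinates $(\tau,E)$, this is the flow $\tau\mapsto\tau+s/\lambda$ on
$$\{(\tau,E):E\in\mathbb T,\ \tau\in\mathbb R/r(E)\mathbb Z\},$$
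with invariant measure $d\tau\,dE$. The function $u$ becomes $u_\lambda$, where $u_\lambda(\tau(x,E),E)=u(M\Gamma(x,E))$.

For large $\lambda$ we have $|J|<r(E)/q$ for all $E$. So we can define
$$\tilde u(\tau+jr(E)/q,\,E)=e(jl/q)\,u(\Gamma(\tau,E))\qquad(\tau\in J,\ j\in\mathbb Z),$$
with $\tilde u=0$ elsewhere. Then $\|\tilde u\|_2=\|u\|_2$.

By Lemma 5, $\tau(x,E)=x+O(\lambda^{-5/4})$ for $x\in J$. The function $u\circ\Gamma$ is $O(\lambda)$-Lipschitz, and the $U_m$ have compact support in $J$. With (5) and (6), this gives $\|u_\lambda-\tilde u\|_\infty=O(\lambda^{-1/4})$. By the analogue of (2) for flows, we may replace $u_\lambda$ by $\tilde u$.

Put
$$Z_m(\omega)=\lambda^{1/2}\int_JU_m(x)\,e\big(\lambda(m\Psi(x)-\omega x)\big)\,dx .$$
For each fixed $\omega$, stationary phase gives $|Z_m(\omega)|^2\to D_m(\omega)$.

The coefficient $\hat u(n,E)=\int_0^{r}\tilde u\,e(-n\tau/r)\,d\tau$ vanishes unless $n\equiv l\pmod q$. In that case
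$$\hat u(n,E)=q\lambda^{-1/2}\sum_mZ_m(\omega)\,e(mE),\qquad\omega=\frac n{\lambda r(E)} .$$
The spectral measure of $\tilde u$ is the sum over $n$ of the images of $r^{-1}|\hat u(n,E)|^2dE$ under $E\mapsto n/(\lambda r(E))$. The derivative of this map has modulus $|\omega r'|/r$. So on $\mathbb R\setminus\{0\}$ the measure is absolutely continuous, with density given almost everywhere by
$$D^\lambda(\omega)=q\sum_{\substack{E\in\mathbb T\\ \lambda\omega r(E)\in l+q\mathbb Z}}\frac q{\lambda|\omega r'(E)|}\ \Big|\sum_mZ_m(\omega)\,e(mE)\Big|^2. \tag{11}$$

Fix $\omega\ne0$ and a compact interval on which $h'\ne0$. Recall that $\lambda r'=\lambda^{1/4}h'r$. On this interval, consecutive points $E$ in (11) are therefore at distance
$$(1+o(1))\,\frac q{\lambda|\omega r'(E)|}=O(\lambda^{-1/4}).$$
The corresponding part of (11) is thus a Riemann sum. The trigonometric polynomials being summed have bounded degree and bounded coefficients, and all terms in (11) are nonnegative. Exhausting $\{h'\neq0\}$ by finite unions of such intervals, we get
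$$\liminf_{\lambda\to\infty}D^\lambda(\omega)\ \ge\ \lim_{\lambda\to\infty}q\int_0^1\Big|\sum_mZ_m(\omega)e(mE)\Big|^2dE=D(\omega)$$
for almost every $\omega$. By dominated convergence, $\int(D-D^\lambda)_+\to0$.

Both spectral measures have total mass $\|u\|_2^2$. Their distance in total variation is therefore $2\int(D-D^\lambda)_+$, which tends to $0$. ∎

*Proof of (f).* By density, assume that $u=u_0\circ\Xi$, where $u_0$ is a trigonometric polynomial of mean zero. Then $u=(u_0\circ\Theta)\circ\Xi^+$. By (10) with $L=1$, the vertical means of $u_0\circ\Theta$ are
$$\int_0^1u_0(x,E+\lambda\Psi(x))\,dx+o(1).$$
They tend to $0$ uniformly in $E$. Indeed, the characters depending only on $x$ integrate to zero, and Lemma 6 applies to the others.

The complement of $J^++\frac1Q\mathbb Z$ in $\mathbb T$ has measure $1-2Q\ell+o(1)$. Hence
$$\limsup_{\lambda\to\infty}\operatorname{dist}(u,\mathcal K(\mathfrak m^+))\le\|u_0\|_\infty\sqrt{1-2Q\ell},$$
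and (3) completes the proof. ∎

Proposition 4 is proved. We need one more fact about a single model.

**Lemma 8.** *Let $f$ be the map of a model $\mathfrak m$. Every element of $\mathcal K(\mathfrak m)$ has absolutely continuous spectral measure for $f$. For each $n$ there are unit vectors $u_1,\dots,u_n\in\mathcal K(\mathfrak m)$ with $\sigma_{u_i,u_j}(f)=\delta_{ij}\,d\omega$.*

*Proof.* The first assertion follows from the formula for $D$ above and from (2).

For large $m$, choose an interval $J_m\subset J$ that $m\Psi'$ maps onto an interval of length $1$. The function
$$|m\Psi''(x)/q|^{1/2}\ \mathbf 1_{J_m+\frac1q\mathbb Z}(x)\ e(my)$$
lies in $\mathcal K_S$, and composition with $S^k$ multiplies it by $e(km(\alpha_2+\Psi'(x)))$. Its spectral measure is therefore $d\omega$. Distinct values of $m$ give orthogonal cyclic spaces. Compose $n$ of these functions with $\Xi$. ∎

## 7. Proof of Theorem 1

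### The induction

Let $v_1,v_2,\dots$ be dense in the unit ball of $L^1(\mathbb R^2)$. Let $\chi_1,\chi_2,\dots$ be the nontrivial characters of $\mathbb T^2$. Fix a metric for weak convergence of probability measures. Let $\mathcal N_n$ be the set of torus homeomorphisms all of whose invariant probability measures are at distance less than $2^{-n}$ from $\mu$. By compactness of the space of measures, $\mathcal N_n$ is $C^0$-open.

Define $\mathfrak m_0$ by choosing a rational $\alpha$ close to $\alpha_*$, an integer $q\geq1$ with $q\alpha_1\in\mathbb Z$, and
$$\Xi=\mathrm{id},\qquad\Psi(x)=\delta_0\cos2\pi qx,\qquad a(x)=\sin^2\pi qx,\qquad J=\big(-\tfrac1{4q},\tfrac1{4q}\big).$$
For $\alpha$ close enough and $\delta_0>0$ small, $|f_0-R_{\alpha_*}|<\varepsilon/2$ on $\Omega_\Delta$.

Suppose that $\mathfrak m_n$, of width $\Delta+2^{-n}$, has been constructed. Write $f_n,V_n,W_n,\mathcal K_n$ for its associated objects. Choose $u_{n,1},\dots,u_{n,n}\in\mathcal K_n$ by Lemma 8, and put
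$$\mathcal E_n=\{\chi_j,\ u_{j,i}:1\le i\le j\le n\}.$$
We apply Proposition 4, taking first $d$ and then $\lambda$ large, to obtain $\mathfrak m_{n+1}$ of width $\Delta+2^{-n-1}$ with the following properties.

**(I1)** $|f_{n+1}-f_n|<2^{-n-2}\varepsilon$ on $\Omega_\Delta$.

**(I2)** $f_{n+1}\in\mathcal N_{n+1}$, and $f_{n+1}$ lies in the interior of each of the previously chosen sets $\mathcal B_1,\dots,\mathcal B_n$. We then choose a closed $C^0$-neighbourhood $\mathcal B_{n+1}\subset\mathcal N_{n+1}$ of $f_{n+1}$.

**(I3)** $V_{n+1}\le W_n+2^{-n}$ and $W_{n+1}\le2^{-n}$.

**(I4)** For $v\in\{v_1,\dots,v_n\}$, we have $[v\circ f_{n+1}^{-k}]\le V_n+2^{-n}$ for all large $|k|$, and
$$[v\circ f_{n+1}^{-k}]\le\max\big([v\circ f_n^{-k}],\,V_n\big)+2^{-n}\qquad\text{for every }k\in\mathbb Z .$$

**(I5)** $\operatorname{dist}(u,\mathcal K_{n+1})\le2^{-n-1}$ for $u\in\mathcal E_n\cup\{\chi_{n+1}\}$.

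**(I6)** $\|\sigma_{u,u'}(f_{n+1})-\sigma_{u,u'}(f_n)\|\le5\cdot2^{-n}$ for $u,u'\in\mathcal E_n$.

To see that this is possible, first use (f) to fix $d$ so that (I5) holds for all large $\lambda$. Conditions (I1)–(I3) then hold for large $\lambda$ by (a), (b) and (d).

For (I4), part (c) gives $k_0$ such that the first inequality holds whenever $\lambda,|k|\ge k_0$. For each of the finitely many $|k|<k_0$, part (a) gives $v\circ(f^+)^{-k}\to v\circ f_n^{-k}$ in $L^1$. So the second inequality holds for all $k$ once $\lambda$ is large.

For (I6), every element of $\mathcal E_n$ is a unit vector within $2^{-n}$ of $\mathcal K_n$, by (I5) at the previous step. By (2), replacing $u,u'$ by their orthogonal projections to $\mathcal K_n$ changes each of the two spectral measures by at most $2\cdot2^{-n}$. Now apply (e).

### The limit

By (I1), the maps $f_n$ converge uniformly on $\Omega_\Delta$ to a holomorphic map $f$ with $|f-R_{\alpha_*}|<\varepsilon$. On $\mathbb T^2$ the convergence is $C^\infty$. So $f$ has Jacobian $1$ and is homotopic to the identity. It is thus a covering of degree one, hence an analytic area-preserving diffeomorphism. It lies in $\overline{\mathcal O}_\mu$ because every $f_n$ does.

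**Flattening.** By (I3), $V_n\to0$. Let $v=v_j$ and $n\ge j$. Iterating (I4) and passing to the limit for each fixed $k$ gives
$$[v\circ f^{-k}]\le\max\Big([v\circ f_{n+1}^{-k}],\ \sup_{i>n}V_i\Big)+2^{-n}\qquad(k\in\mathbb Z).$$
The first part of (I4) then gives
$$\limsup_{|k|\to\infty}\,[v\circ f^{-k}]\le\sup_{i\ge n}V_i+2^{1-n}.$$
Let $n\to\infty$. By density of the $v_j$, the map $f$ is flattening. By Lemma 3 it is strongly spreading.

**Unique ergodicity and minimality.** By (I2), $f\in\mathcal B_n\subset\mathcal N_n$ for every $n\geq1$. So $\mu$ is its only invariant probability measure. Every nonempty compact invariant set supports an invariant probability measure, and $\mu$ has full support. Hence $f$ is minimal.

**Spectrum.** Let $u,u'\in\mathcal E_n$. By (I6), the measures $\sigma_{u,u'}(f_i)$ converge in total variation. Their Fourier coefficients converge to those of $\sigma_{u,u'}(f)$. Therefore
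$$\|\sigma_{u,u'}(f)-\sigma_{u,u'}(f_n)\|\le10\cdot2^{-n}. \tag{12}$$

By (12), (I5), (2) and Lemma 8, the measure $\sigma_{\chi_j,\chi_j}(f)$ is within $12\cdot2^{-n}$ of an absolutely continuous measure for every $n\ge j$. So it is absolutely continuous. The $\chi_j$ span a dense subspace of $L^2_0(\mu)$, so the spectral theorem gives a decomposition
$$L^2_0(\mu)\cong\int_{\mathbb T}^\oplus\mathcal H_\omega\,d\omega$$
in which composition with $f$ is multiplication by $e(\omega)$.

Let $\mathsf G_n(\omega)$ be the Gram matrix of the vectors $u_{n,1}(\omega),\dots,u_{n,n}(\omega)\in\mathcal H_\omega$. Its entries are the densities of the measures $\sigma_{u_{n,i},u_{n,j}}(f)$. By (12),
$$\int_{\mathbb T}\sum_{i,j}|\mathsf G_n(\omega)_{ij}-\delta_{ij}|\,d\omega\le10\,n^22^{-n}.$$
Outside a set of measure at most $10\,n^22^{-n}$, the integrand is less than $1$. There $\mathsf G_n(\omega)$ is invertible, so $\dim\mathcal H_\omega\ge n$. Letting $n\to\infty$ shows that $\dim\mathcal H_\omega=\infty$ for almost every $\omega$.

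Thus $f$ has countable Lebesgue spectrum, and it is mixing by the Riemann–Lebesgue lemma. ∎
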